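# Giroux's conjecture on contact transformations over closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every closed surface $S$ with $\chi(S)<0$, the natural map $\mathrm{Diff}(S)\to\mathrm{Cont}(ST^*S)$ is a homotopy equivalence. Giroux conjectured this in 2001. We deduce it from a theorem that makes families of contact structures on Seifert manifolds tangent to the fibres, with any number of parameters. The same theorem shows that every component of the space of tight contact structures on $T^3$ is homotopy equivalent to a circle.

## 1. Introduction

Contact structures are positive and cooriented, and contactomorphisms preserve the coorientation.

### Previous results

Let $ST^*S$ be the manifold of cooriented contact elements of a surface $S$. For compact orientable $S$ other than the sphere and the torus, Giroux [G3, Theorem 1] stated that
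$$\mathrm{Diff}(S)\longrightarrow \mathrm{Cont}(ST^*S) \tag{1}$$
is bijective on $\pi_0$. He conjectured that it is a homotopy equivalence. The best results known are the following.

* Giroux and Massot [GM] corrected the proof of the $\pi_0$ statement. For Legendrian circle bundles over closed orientable surfaces of positive genus, they computed the contact mapping class group and showed that the space of contact structures has fundamental group $\mathbb Z$. Geiges and Klukas [GK] had treated the standard $T^3$.
* Eliashberg and Mishachev [EM] proved that the space of tight contact structures on $\mathbb R^3$, standard at infinity, is contractible.
* Using this, Fernández, Martínez-Aguinaga and Presas [FMP, Theorem 1.4.5] proved the conjecture, relative to the boundary, for orientable surfaces with **non-empty boundary**.

The closed case remained open. To my knowledge, even $\pi_1\mathrm{Cont}(ST^*S)$ had not been determined for a closed surface of positive genus.

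### New results

Let $V$ be a compact connected oriented 3-manifold with a Seifert fibration $\pi\colon V\to S$. The base $S$ is a surface with cone points, and it may be non-orientable. Call $S$ *small* if it is a sphere with at most three cone points or a projective plane with at most one. Call a contact structure *vertical* if it is tangent to the fibres.

**Theorem A.** *Suppose $S$ is not small. Let $\xi_s$, $s\in D^k$, $k\ge1$, be a family of contact structures on $V$. Suppose they are all vertical near $\partial V$, and vertical everywhere for $s\in\partial D^k$. Then the family is homotopic to a family of vertical contact structures, by a homotopy that is stationary near $\partial V$ and for $s\in\partial D^k$.*

**Theorem B.** *Let $V$ be closed, $S$ not small, and $\eta$ a vertical contact structure.*

1. *The component of $\eta$ in the space of all contact structures is homotopy equivalent to $S^1$ if $S$ is orientable, and is contractible otherwise.*
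2. *The inclusion of the fibre-preserving contactomorphisms in $\mathrm{Cont}(V,\eta)$ is a homotopy equivalence onto a union of components. If $\chi^{\rm orb}(S)<0$, this union is the whole group.*

**Corollary C.**

1. *For every closed surface with $\chi(S)<0$, orientable or not, the map (1) is a homotopy equivalence. In particular, $\mathrm{Cont}(ST^*S)$ has contractible components.*
2. *For the torus and the Klein bottle, (1) is a homotopy equivalence on identity components.*
3. *For every tight $\xi$ on $T^3$, the identity component of $\mathrm{Cont}(T^3,\xi)$ is homotopy equivalent to $T^2$. The component of $\xi$ in the space of contact structures is homotopy equivalent to $S^1$.*

Small bases are not treated here. Theorem A is false for the double cover $S^3$ of $ST^*S^2$: up to homotopy, its vertical structures form a circle and its tight structures form a 2-sphere [EM].

### Method

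In the closed case one must cut along a torus. A convex torus isotopic to a fibred one can have arbitrarily many dividing curves, and then no standard torus lies near it. This prevents a direct use of the microfibration method of [FMP].

The new ingredient is Proposition 8. If a contact structure is vertical near one torus, with any number of dividing curves, then a torus crossing it can be standardized in an arbitrarily thin neighbourhood. This is a statement about a single contact structure, so it can be used with any number of parameters.

The idea of using two crossing tori is due to Ghiggini and Massot, who applied it to one-parameter families by discretization (see the proof of [GM, Proposition 2.4]). The use of microfibrations in §4 follows [FMP]. The use of parallel copies in §6 goes back to Hatcher [Ha].

## 2. Preliminaries

For a compact family, "near $Z$" means on a neighbourhood of $Z$ independent of the parameter. Spaces defined by such conditions, or by compact support, carry the direct limit of the $C^\infty$ topologies. Isotopies and homotopies of contact structures are stationary near the boundary, and we pass between them by Gray's theorem.

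We prove weak homotopy equivalences, which we call *equivalences*. The spaces in Theorem B and Corollary C have the homotopy type of CW complexes, so this suffices. From now on $S$ is not small.

### Vertical structures

For $P\subset S$ put $V_P=\pi^{-1}(P)$. Suppose $P$ is a disc, strip or annulus without cone points, with coordinates $(x,y)$. Write $V_P=P\times\mathbb R/2\pi\mathbb Z$, oriented by $dx\wedge dy\wedge d\theta$. A vertical contact structure on $V_P$ has the form
$$\ker(\cos\psi\,dx-\sin\psi\,dy),\qquad \psi\colon V_P\to\mathbb R/2\pi\mathbb Z,\quad \partial_\theta\psi>0,$$
for a unique *angle function* $\psi$. Near a cone point, the same holds in a uniformizing chart.

The *degree* of the structure is the degree of $\psi$ on a regular fibre. We write $\eta_d$ for the structure with $\psi=d\theta$. Over a simply connected base, every vertical structure of degree $d$ equals $\eta_d$ for a suitable choice of $\theta$. The interior of the universal cover of $S$ is a plane, so vertical structures on $V$ are universally tight.

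Suppose $\psi$ and $\psi+f$ are angle functions, with $f$ real-valued. Then so is $\psi+\rho f$, for any function $\rho\colon P\to[0,1]$. We call this *cutting off*.

A *curve* will mean an embedded arc or a two-sided simple closed curve in $S$ that avoids the cone points. A vertical structure is pulled back from $ST^*S$ by a fibrewise covering, so vector fields on the base lift to contact vector fields. Hence $V_C$ is convex for every curve $C$. If the vector field transverse to $C$ has direction $(\cos\varphi,\sin\varphi)$, the dividing set is
$$\{\cos(\psi+\varphi)=0\}. \tag{2}$$

Multiplying a contact Hamiltonian by a function $\rho$ on the base changes its vector field $X$ into $\rho X$ plus a field tangent to the fibres. So, wherever a structure is vertical, contact vector fields positively transverse to $V_C$ can be patched by partitions of unity on the base. In particular, convex annuli glue to convex surfaces along fibres near which the structure is vertical. Near such boundary fibres we always use a contact vector field lifted from the base.

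The *twisting* of a Legendrian knot isotopic to a regular fibre is measured against the fibre framing, transported by the isotopy. The fibres of a vertical structure of degree $d$ have twisting $-d$.

### Quoted results

We use Legendrian realization, and the fact that convex tori and annuli in tight manifolds have no contractible dividing curves [H, §3]. We say that something can be achieved by a *local isotopy* at $V_C$ if it can be achieved by an isotopy supported in any prescribed neighbourhood of $V_C$ and away from $\partial V_C$.

**(F1) Genericity** ([G1]; [H, Proposition 3.1]). If $\xi$ is vertical near $\partial V_C$, then $V_C$ can be made convex by a local isotopy of $\xi$.

**(F2) Flexibility** ([G1]; [GM, Proposition 1.4]). Suppose also that $V_C$ is convex. Suppose its dividing set is isotopic, relative to the boundary, to a multicurve meeting each fibre transversally in $2n>0$ points. Then a local isotopy makes $\xi$ vertical of degree $n$ near $V_C$. (Flexibility gives the required characteristic foliation, and this determines the germ.)

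**(F3) Slopes and twisting** ([G2, Lemma 3.6 and Proposition 4.10]; [GM, Proposition 2.1]). Consider a vertical structure of degree $d$ over an annulus, and let $T$ be the torus over the core. Every convex torus isotopic to $T$ has dividing curves parallel to those of $T$. Every Legendrian knot isotopic to a fibre has twisting at most $-d$.

**(F4) Solid tori** ([H, Theorem 2.3] for connectedness; [FMP, Theorem 1.4.1], which rests on [EM]). Fix a germ of contact structure along the boundary of a solid torus. Suppose the boundary is convex with two longitudinal dividing curves. Then the space of tight extensions of the germ is weakly contractible.

In [FMP] the boundary contains a Legendrian meridian with $\mathrm{tb}=-1$. This is no restriction, since every collar contains a parallel convex torus with such a meridian.

Such a solid torus embeds in the standard $\mathbb R^3$ as a neighbourhood of the unknot with $\mathrm{tb}=-1$. By Bennequin's inequality, *every Legendrian core has twisting at most $0$ relative to the framing given by the dividing curves.*

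**(F5) Microfibrations** ([We, Lemma 2.2]). A map is a *Serre microfibration* if every homotopy lifting problem for a disc can be solved for a short time. A Serre microfibration with weakly contractible fibres is a Serre fibration.

### Dividing sets on fibred surfaces

Let $\eta$ be vertical of degree $d$. Let $\Xi(\eta)$ be the space of contact structures that equal $\eta$ near $\partial V$ and are isotopic to $\eta$.

**Lemma 1.** *Let $\xi\in\Xi(\eta)$.*

*(a) Suppose $S$ is closed and $C$ is a closed curve of infinite order in $\pi_1^{\rm orb}(S)$. Then every $\xi$-Legendrian knot isotopic to a regular fibre has twisting at most $-d$. If $V_C$ is $\xi$-convex, its dividing curves are parallel to those for $\eta$, and its dividing set has geometric intersection number at least $2d$ with the fibre.*

*(b) Suppose $C$ is a proper arc and $V_C$ is $\xi$-convex. Then its dividing set is isotopic, relative to the boundary, to the one for $\eta$.*

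*Proof.* Write $\xi=h_1^*\eta$ for an isotopy $h_u$.

(a) Lift the isotopy to the circle bundle over the annular cover of $S$ associated with $C$, and apply (F3). This gives the twisting bound and the slope. If the intersection number is $2n$, then (F2) produces fibres of twisting $-n$, so $n\ge d$.

(b) Lift $C$ to the universal cover of $S$. Delete all of the boundary of that cover except small open intervals around the two ends of the lifted arc. What remains is a strip $[0,1]\times\mathbb R$. We may assume that the arc is $\{y=0\}$ and that $\eta=\eta_d$. The annuli $h_u(V_C)$ lift over this strip.

Embed the strip in $(\mathbb R/2\mathbb Z)\times\mathbb R$, and close up $h_1(V_C)$ with the annulus over $[1,2]\times\{0\}$. The result is a convex torus. As in (a), it has at least $2d$ dividing curves, all parallel to $\{\theta=\text{const}\}$. They meet a fibre over $[1,2]\times\{0\}$ in only $2d$ points. So there are exactly $2d$ of them, and each crosses the added annulus once. This proves (b). ∎

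## 3. The boundary germ and the case of a disc

**Lemma 2.** *In proving Theorem A we may assume that all $\xi_s$ lie in $\Xi(\eta)$ for one vertical structure $\eta$.*

*Proof.* Put $\eta=\xi_{s_0}$ with $s_0\in\partial D^k$. If $V$ is closed, there is nothing more to do.

Otherwise, over a collar of $\partial S$ write the angle functions as $\psi_{s_0}+f_s$, where $f_s$ is real-valued and continuous in $s$, and $f_{s_0}=0$. Let $\rho$ be a cutoff function on the collar, equal to $1$ near $\partial S$. Let $h_s$ slide each point along its fibre until $\psi_{s_0}$ has changed by $\rho f_s$. This is a fibrewise diffeomorphism, and $h_s^*\eta=\xi_s$ near $\partial V$.

Fibrewise diffeomorphisms preserve verticality, so we may replace $\xi_s$ by $(h_s)_*\xi_s$. ∎

**Lemma 3.** *Let $S$ be a disc with at most one cone point. For any vertical structure, $\partial V$ has two longitudinal dividing curves. Theorem A holds for $S$.*

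*Proof.* Work over a round uniformizing disc with polar angle $\varphi$. The function $\psi+\varphi$ is invariant under the deck group, so it descends to a submersion $\partial V\to\mathbb R/2\pi\mathbb Z$. This submersion has degree one on the meridian. Its level sets are therefore connected and longitudinal. By (2), the dividing set consists of two of them.

By (F4), $\Xi(\eta)$ is weakly contractible. Let $\psi$ be the angle function of $\eta$. Since $\pi_1\partial V\to\pi_1V$ is onto, the vertical structures equal to $\eta$ near $\partial V$ correspond to the real functions $f$ on $V$ that vanish near $\partial V$ and satisfy $\partial_\theta(\psi+f)>0$. These form a convex set. Its inclusion in $\Xi(\eta)$ is therefore an equivalence. By Lemma 2, this is Theorem A. ∎

## 4. Cutting along a curve

Fix $\eta$ vertical of degree $d$. Let $C$ be either a proper arc or, if $S$ is closed, a closed curve of infinite order. Fix a product neighbourhood $C\times[-1,1]$ without cone points, and put $C_r=C\times\{r\}$, so that $C=C_0$.

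Say that $\xi\in\Xi(\eta)$ is *straight along $C_r$* if it is vertical **of degree $d$** near $V_{C_r}$. Say that $\xi$ is *straightenable* if, for each $r\in(-1,1)$, it can be made straight along $C_r$ by a local isotopy at $V_{C_r}$.

When we cut the base, we round corners inside the region where the structures are vertical.

**Lemma 4.** *Suppose $\xi\in\Xi(\eta)$ is straight along $C_r$ and $C_{r'}$, where $r<r'$. Put $Q=C\times[r,r']$. Then $\xi|_{V_Q}$ is isotopic, relative to the boundary, to a vertical structure.*

*Proof.* Suppose first that $C$ is an arc. Near $\partial V_Q$ we have two angle functions $\psi_\xi$ and $\psi_\eta$, which agree near $\partial V$. By Lemma 1(b) and (2), their difference has winding number zero along $C_r$ and along $C_{r'}$. It therefore lifts to a real function near $\partial V_Q$.

Cutting it off gives a vertical structure on $V_Q$ that equals $\xi$ near the boundary. By Lemma 3 and (F4), this structure is isotopic to $\xi|_{V_Q}$.

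Now suppose $C$ is closed. Choose an arc $a$ joining the two boundary circles of $Q$, and make $V_a$ convex by (F1). Its dividing set has $2d$ endpoints on each boundary circle. Call a dividing arc *spanning* if it joins the two circles.

If there were fewer than $2d$ spanning arcs, Legendrian realization of a core of $V_a$ would give a knot of twisting greater than $-d$. This contradicts Lemma 1(a). So the dividing set consists of $2d$ spanning arcs, and (F2) makes $\xi$ vertical near $V_a$.

By Lemma 1(a) and (2), $\psi_\xi$ and $\psi_\eta$ are homotopic on each boundary torus of $V_Q$. Hence their difference lifts to a real function near $V_{\partial Q\cup a}$. We conclude as in the first case, over the disc obtained by cutting $Q$ along $a$. ∎

We also need to transfer a path of contact structures to a nearby starting point. Represent contact structures by unit 1-forms for a fixed metric. Let $\rho$ be a function on $S$, supported in $C\times(-1,1)$ and equal to $1$ near $C$. Given a path $\ker\alpha^t$, $t\in[0,1]$, and a structure $\ker\alpha'$ close to $\ker\alpha^0$, consider
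$$t\longmapsto\ker\bigl(\alpha^t+(1-t\rho)(\alpha'-\alpha^0)\bigr). \tag{3}$$
The contact condition is open, so this is a path of contact structures. It has the following properties.

* It starts at $\ker\alpha'$, and its endpoint equals $\ker\alpha^1$ near $V_C$.
* It is stationary wherever $\alpha^t$ is stationary and $\rho\,(\alpha'-\alpha^0)=0$.
* It is the original path when $\alpha'=\alpha^0$.

**Proposition 5.** *Assume Theorem A holds for the base $C\times[0,1]$. Let $\xi_s\in\Xi(\eta)$, $s\in D^k$, be straightenable for all $s$ and straight along $C$ for $s\in\partial D^k$. Then the family is homotopic, relative to $\partial D^k$, to a family that is straight along $C$.*

*Proof.* Put $\Omega=V_{C\times(-1,1)}\setminus\partial V$. Let $F(\xi)$ be the space of paths of contact structures that start at $\xi$, are stationary outside a compact subset of $\Omega$, and end at a structure straight along $C$.

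*Step 1: if $\xi$ is straightenable, then $F(\xi)$ is weakly contractible.*

The space is non-empty by definition. Consider a map from a sphere to $F(\xi)$. All its paths are stationary outside $V_{C\times[-r',r']}$ for some $r'\in(0,1)$.

Fix $r\in(r',1)$. An isotopy supported close to $V_{C_{\pm r}}$ makes $\xi$ straight along $C_{\pm r}$. Pullback by its final diffeomorphism $g$ identifies $F(\xi)$ with $F(g^*\xi)$, and does not change the supports of our paths. So we may assume that $\xi$ is straight along $C_{\pm r}$.

Put $Q=C\times[-r,r]$. Let $X$ be the space of contact structures on $V_Q$ that equal $\xi$ near the boundary and are isotopic to $\xi|_{V_Q}$. Let
$$X^{\rm vert}\subset X^{\rm str}\subset X$$
be the subspaces of vertical structures and of structures straight along $C$.

The space $X^{\rm vert}$ is non-empty by Lemma 4. So $X^{\rm vert}\to X$ is an equivalence, by Theorem A for $Q$.

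Next, every map $(D^l,\partial D^l)\to(X^{\rm str},X^{\rm vert})$ can be deformed in $X^{\rm str}$, relative to $\partial D^l$, into $X^{\rm vert}$. For $l=0$, extend the structure by $\xi$ outside $V_Q$ and apply Lemma 4 to the two halves of $Q$. For $l\ge1$, apply Theorem A to the two halves. Thus $X^{\rm vert}\to X^{\rm str}$ is also an equivalence.

It follows that $X^{\rm str}\to X$ is an equivalence. Its homotopy fibre, the space of paths in $X$ from $\xi$ to $X^{\rm str}$, is weakly contractible. Our map from the sphere to $F(\xi)$ factors through this space, so it is null-homotopic.

*Step 2: choosing the paths continuously.*

Let $E=\{(s,\gamma):s\in D^k,\ \gamma\in F(\xi_s)\}$. The projection $E\to D^k$ is a Serre microfibration. Indeed, given a compact family in $E$ and a homotopy of its projection, formula (3) lifts the homotopy for a short time.

By Step 1 and (F5), the projection is a Serre fibration with weakly contractible fibres. The section over $\partial D^k$ given by constant paths therefore extends over $D^k$. The extension is the required homotopy. ∎

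**Corollary 6.** *Theorem A holds when $\partial S\neq\emptyset$.*

For orientable bases without cone points, this is essentially [FMP, Theorem 1.4.5].

*Proof.* Induct on the number of disjoint proper arcs needed to cut $S$ into discs with at most one cone point each. Lemma 3 starts the induction.

For the inductive step, apply Lemma 2 and let $C$ be one of the arcs. Every element of $\Xi(\eta)$ is straightenable, by (F1), Lemma 1(b) and (F2). Since $C\times[0,1]$ is a disc, Proposition 5 makes the family vertical near $V_C$. Now apply the induction hypothesis to the components of $S$ cut along $C$. ∎

## 5. Two crossing tori

### A bound on spanning arcs

**Lemma 7.** *Let $\zeta$ be a tight contact structure on $M=[0,1]\times\mathbb R\times S^1$, with coordinates $(x,y,\theta)$. Suppose that:*

* *$\zeta$ is invariant under a translation $\tau\colon y\mapsto y+\ell$, with $\ell>0$;*
* *$\zeta=\eta_m$ near $\partial M$;*
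* *$\zeta$ is vertical of degree $d$ near some interior fibre $L$.*

*Let $A$ be a convex annulus isotopic to $\{y=0\}$ relative to a neighbourhood of its boundary. Then the dividing set of $A$ has at most $2d$ spanning arcs.*

*Proof.* Use the contact vector field $\partial_y$ near $\partial A$. The number of spanning arcs is even, say $2n$, and we may assume $n>0$. There are then no essential closed dividing curves. By tightness, there are no contractible ones.

Extend the isotopy from $\{y=0\}$ to $A$ to a compactly supported ambient isotopy. For large $N$, its conjugates by $\tau^{N}$ and $\tau^{-N}$ have disjoint supports, lying on opposite sides of $L$. Pull $\zeta$ back by both. We obtain a tight structure on
$$U=[0,1]\times[-N\ell,N\ell]\times S^1 .$$
It equals $\eta_m$ near the side faces $x=0,1$, and it is unchanged near $L$. The top and bottom faces $y=\pm N\ell$ are convex and have the *same* dividing set $\Gamma\subset[0,1]\times S^1$.

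Round the four corners of the rectangle inside the region where the structure is $\eta_m$. Then $\partial U$ is a convex torus. We compute its dividing set.

The endpoints of $\Gamma$ lie at $\theta\in\frac\pi m\mathbb Z$. Order them cyclically by increasing $\theta$, and travel counterclockwise around the rectangle. Along each side, together with its two corners, the outward normal turns by $\pi$. By (2), $\theta$ decreases by $\pi/m$ along each dividing arc there. This gives the following rule.

> Travelling counterclockwise, a side face joins each endpoint on one copy of $\Gamma$ to the preceding endpoint on the other copy.

Suppose $\Gamma$ has a boundary-parallel arc. Take an innermost one, say with consecutive endpoints $p_i,p_{i+1}$ on $x=0$. The case $x=1$ is symmetric. Its two copies lie on the following portion of the dividing set:
$$p_{i+2}^{\rm top}\to p_{i+1}^{\rm bot}\to p_i^{\rm bot}\to p_{i+1}^{\rm top}\to p_i^{\rm top}\to p_{i-1}^{\rm bot}.$$
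This zigzag is isotopic to a direct arc from $p_{i+2}^{\rm top}$ to $p_{i-1}^{\rm bot}$. That is the arc which the rule prescribes once $p_i$ and $p_{i+1}$ are deleted. So we may delete the boundary-parallel arcs one at a time, keeping the rule, without changing the isotopy class of the multicurve on $\partial U$.

Now only the $2n$ spanning arcs remain. Any winding they have in the $\theta$ direction cancels between the top and the bottom. One circuit of the rectangle therefore moves a strand back by two spanning arcs. Hence $\partial U$ has exactly two dividing curves. Each has class $\pm(\lambda-n\mu)$, where $\lambda$ is the fibre and $\mu$ is the counterclockwise meridian.

These curves are longitudinal, and their framing is $-n$ relative to the fibre framing. By the consequence of (F4) noted above, every Legendrian core of $U$ has twisting at most $-n$. The fibre $L$ is a core of twisting $-d$. Thus $n\le d$. ∎

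### Choice of curves

Let $S$ be closed. Since it is not small, it carries a flat or hyperbolic metric. Call a closed geodesic *simple* if its distinct lifts to the universal cover $\tilde S$ are disjoint. Such a geodesic is a simple closed curve, possibly one-sided, or a segment joining two cone points of order two.

There are two distinct simple geodesics that meet.

* The flat cases are the torus, the Klein bottle, $S^2(2,2,2,2)$ and $\mathbb RP^2(2,2)$. Take a rectangular metric, and a horizontal and a vertical geodesic.
* In the hyperbolic case, the complement of the cone points contains two two-sided simple closed curves that cannot be isotoped apart. By the usual straightening of curves (cf. [T, Chapter 13]), each is isotopic in that complement to a boundary component of a thin neighbourhood of a simple geodesic. These two geodesics must be distinct and must meet.

Let $\mathcal B$ and $\mathcal C$ be the one-parameter families of equidistant curves at small positive distance from these two geodesics, on a chosen side. Each family sweeps out an annulus. Its members are two-sided simple closed curves of infinite order that avoid the cone points. Any $b\in\mathcal B$ and $c\in\mathcal C$ have the following properties.

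1. They are transverse, and they have lifts $\tilde b,\tilde c\subset\tilde S$ that cross exactly once.
2. If $\beta$ generates the stabilizer of $\tilde b$, then $\operatorname{dist}(\tilde c,\beta^N\tilde c)\to\infty$ as $N\to\infty$.

To see the second property in the flat case, note that $\beta$ is a translation transverse to $\tilde c$. In the hyperbolic case, $\beta^N\tilde c$ converges to the attracting fixed point of $\beta$, which is not an endpoint of $\tilde c$.

### The key proposition

**Proposition 8.** *Let $S$ be closed, $\eta$ vertical of degree $d$, and $\xi\in\Xi(\eta)$. Suppose that for some $c\in\mathcal C$, the structure $\xi$ is vertical near $V_c$, of any degree $m$. Then for every $b\in\mathcal B$, a local isotopy at $V_b$ makes $\xi$ vertical of degree $d$ near $V_b$.*

*Proof.* The curve $c$ cuts $b$ into arcs. Apply (F1) to each of them. This makes $V_b$ convex and keeps $\xi$ vertical near $V_c$.

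Let $2n$ be the geometric intersection number of the dividing set of $V_b$ with the fibre. Lemma 1(a) gives $n\ge d$. By (F2), it suffices to prove $n\le d$.

Let $\tilde V\to\tilde S$ be the pulled-back circle bundle, which covers $V$. Choose an isotopy $h_u$ with $h_1^*\eta=\xi$, and lift it to $\tilde V$. The lift commutes with deck transformations. It moves the projections of points to $\tilde S$ by less than some constant $R$.

*Step 1: a wide strip.* Put $c_0=\tilde c$ and $c_1=\beta^N\tilde c$. Take $N$ so large that their closed $R$-neighbourhoods $W_0$ and $W_1$ are disjoint. Let $a$ be the arc of $\tilde b$ from $c_0$ to $c_1$.

The dividing set of $V_b$ lifts to $2n$ lines in $\tilde V_{\tilde b}$, each running from one end to the other. So the $\xi$-convex annulus $\tilde V_a$ has at least $2n$ spanning arcs.

Let $\Sigma$ be the union of $W_0$, $W_1$ and the strip between them. Choose coordinates $\Sigma=[-\frac13,\frac43]\times\mathbb R$ such that:

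* $c_i=\{x=i\}$ and $W_i=\{|x-i|\le\frac13\}$;
* a generator $\gamma_i$ of the stabilizer of $c_i$ acts on $W_i$ by $y\mapsto y+1$;
* $a$ coincides with $\{y=0\}$ near its endpoints.

This is possible because $W_0$ and $W_1$ are disjoint: choose the coordinates on each, and extend them across the middle strip. Then choose $\theta$ so that $\eta=\eta_d$ over $\Sigma$.

Over $W_i$, the deck transformation $\gamma_i$ preserves $\eta_d$ and covers a translation. It therefore has the form
$$(x,y,\theta)\mapsto(x,\;y+1,\;\theta+2\pi k_i/d),\qquad k_i\in\mathbb Z .$$
So over $W_i$, the map $\gamma_i^d$ coincides with $\tau(x,y,\theta)=(x,y+d,\theta)$.

*Step 2: a periodic contact structure.* The vector field generating $h_u$ is thus $\tau$-invariant over $W_0\cup W_1$. The trajectories starting near $\tilde V_{c_i}$ stay over the interior of $W_i$. Multiply this vector field by a suitable cutoff function of $x$. We obtain a $\tau$-equivariant isotopy $g_u$, supported over the interior of $W_0\cup W_1$, that agrees with $h_u$ near $\tilde V_{c_0\cup c_1}$.

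Let $M=[0,1]\times\mathbb R\times S^1$ and $\zeta=(g_1^*\eta)|_M$. Then $\zeta$ is tight and $\tau$-invariant. It equals $\eta_d$ near $x=\frac12$, and it equals $\xi$ near $\partial M$.

The isotopy $f_u=g_u^{-1}h_u$ is the identity near $\partial M$, so it preserves $M$. It satisfies $f_1^*\zeta=\xi$. Hence $A=f_1(\tilde V_a)$ is a $\zeta$-convex annulus with at least $2n$ spanning arcs. It is isotopic to $\{y=0\}$ relative to a neighbourhood of its boundary.

*Step 3: the boundary.* Near $\partial M$, the structure $\zeta$ is vertical of degree $m$. Apply (F3) to the isotopy $g_u$ in $\tilde V_\Sigma/\tau$. It shows that the dividing curves of $\zeta$ on $\partial M/\tau$ are parallel to $\{\theta=\text{const}\}$.

By (2), the angle function of $\zeta$ near $\partial M$ is therefore $m\theta+w$, with $w$ real-valued and $\tau$-invariant. Replace the coordinate $\theta$ by $\theta+\rho(x)w/m$, where $\rho$ is a cutoff function equal to $1$ near $x=0,1$ and supported close to these values. Then $\zeta=\eta_m$ near $\partial M$, and the conclusions of Step 2 still hold.

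Lemma 7 now gives $2n\le2d$. ∎

## 6. Proofs of the main results

### Proof of Theorem A

By Corollary 6, we may assume $V$ is closed. Put $\eta=\xi_{s_0}$ for some $s_0\in\partial D^k$, and let $d$ be its degree. By Lemma 1(a), isotopic vertical structures have the same degree. So $\xi_s$ has degree $d$ for all $s\in\partial D^k$. After reparametrizing, we may assume that $\xi_s$ is vertical for $s$ in a collar of $\partial D^k$.

*Step 1: make each $\xi_s$ vertical near some torus $V_c$.*

Choose $k+1$ curves $c^0,\dots,c^k\in\mathcal C$ with disjoint annular neighbourhoods. Fix $s$ and $j$. By (F1), Lemma 1(a) and (F2), there is a path from $\xi_s$ to a structure that is vertical, of some degree, near $V_{c^j}$. The path is stationary except over the $j$-th annulus. By (3), such paths can be chosen continuously for all parameters in a neighbourhood $O_s$ of $s$. We take the same $O_s$ for every $j$.

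Take a fine triangulation of $D^k$ and pass to its barycentric subdivision. We arrange that each closed vertex star lies in some $O_s$, and that the stars of boundary vertices lie in the collar.

For a vertex $v$, let $j(v)$ be the dimension of the simplex with barycentre $v$. Over the star of $v$, choose a continuous family of paths as above, with $j=j(v)$. If $v\in\partial D^k$, choose the constant paths. Let $\mu_v$ be the barycentric coordinate of $v$, and put
$$t_v(s)=\min\{1,(k+1)\mu_v(s)\}.$$

For each $s$, the vertices with $t_v(s)>0$ have distinct indices $j(v)$, so their paths have disjoint supports. Run these paths simultaneously, the path of $v$ up to time $t_v(s)$. This is a continuous homotopy of the family, stationary on $\partial D^k$.

For every $s$, some $t_v(s)$ equals $1$. So, after the homotopy, each $\xi_s$ is vertical near at least one of the tori $V_{c^j}$.

*Step 2: make all $\xi_s$ vertical near one fixed torus.*

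Fix $b\in\mathcal B$, with a product neighbourhood made of curves of $\mathcal B$. By Step 1 and Proposition 8, every $\xi_s$ is straightenable for $C=b$. Theorem A holds for the annulus by Corollary 6. Proposition 5 therefore makes the whole family vertical near $V_b$, relative to $\partial D^k$.

*Step 3.* Apply Corollary 6 to the components of $S$ cut along $b$. ∎

### Proof of Theorem B

Let $\Xi^{\rm vert}$ be the space of vertical contact structures. Let $\Xi'$ be the union of the components of the space of all contact structures that meet it. Theorem A says that $\Xi^{\rm vert}\to\Xi'$ is an equivalence.

(1) Fix a Riemannian metric on the orbifold $S$. The structures in the component of $\eta$ in $\Xi^{\rm vert}$ are obtained from $\eta$ by rotating its conormal direction through an angle $f$. Here $f$ is a section over $V$ of the pullback of the real orientation line bundle of $S$. The only constraint is the inequality $\partial_\theta(\psi+f)>0$ in local orthonormal frames, and this condition is convex.

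Two such sections give the same structure exactly when their difference is locally constant with values in $2\pi\mathbb Z$. These differences form the group $\mathbb Z$ if $S$ is orientable, and the trivial group otherwise. The component is the quotient of a convex open set by this group of translations. This proves (1).

(2) Let $\mathcal D^f$ be the group of diffeomorphisms of $V$ that preserve the orientation and send fibres to fibres. Let $\mathcal D'$ be the union of the components of $\mathrm{Diff}(V)$ that meet it.

The manifold $V$ is Haken, because it is irreducible and contains the incompressible torus $V_b$. For Haken Seifert manifolds, the space of Seifert fibrations has contractible components [HKMR, Chapter 3]. In other words, $\mathcal D^f\to\mathcal D'$ is an equivalence.

Consider the square
$$\begin{array}{ccc}\mathcal D^f&\longrightarrow&\mathcal D'\\ \downarrow&&\downarrow\\ \Xi^{\rm vert}&\longrightarrow&\Xi'\end{array}$$
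whose downward maps are $\phi\mapsto\phi_*\eta$. Both are Serre fibrations by Gray's theorem. For the left one, note that the Moser vector field of a path of vertical structures is $-(\dot\psi/\partial_\theta\psi)\,\partial_\theta$, which is tangent to the fibres.

Both horizontal maps are equivalences. Hence so is the map between the fibres over $\eta$,
$$\mathrm{Cont}(V,\eta)\cap\mathcal D^f\longrightarrow\mathrm{Cont}(V,\eta)\cap\mathcal D'.$$
The target is a union of components of $\mathrm{Cont}(V,\eta)$. If $\chi^{\rm orb}(S)<0$, every diffeomorphism of $V$ is isotopic to a fibre-preserving one [Wa, Satz 10.1], so the target is the whole group. ∎

### Proof of Corollary C

A fibre-preserving contactomorphism of $ST^*S$ is the lift of the diffeomorphism it induces on $S$. So the fibre-preserving subgroup is exactly $\mathrm{Diff}(S)$, and Theorem B(2) gives the equivalences in parts 1 and 2. When $\chi(S)<0$, the components of $\mathrm{Diff}(S)$ are contractible [EE].

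For part 3, every tight contact structure on $T^3$ is diffeomorphic to some $\eta_d$, by the classification of Giroux and Kanda [K]. Theorem B(1) gives the circle.

The identity component of the group of fibre-preserving contactomorphisms of $\eta_d$ is a finite cover of $\mathrm{Diff}_0(T^2)$. The inclusion of the translations $T^2\to\mathrm{Diff}_0(T^2)$ is a homotopy equivalence [EE], and it lifts to this cover. So the cover is trivial, and Theorem B(2) finishes the proof. ∎
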